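\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\a}{\alpha}
\newcommand{\z}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title[The denseness of $\zeta(1/2+it,\alpha)$]
{The denseness of the values of the Hurwitz zeta-function on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the values of the Hurwitz zeta-function $\z(s,\a)$ on the line $\Re(s)=1/2$ are dense in the complex plane for every $\a$ outside a set of Hausdorff dimension zero. For these parameters this settles the analogue of Ramachandra's denseness problem. For almost every $\a$ we also obtain an asymptotic formula for the time that the curve spends in a given disk. The results are unconditional.
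\end{abstract}

\maketitle

\section{Introduction}

For $0<\a\le1$ let $\z(s,\a)$ be the Hurwitz zeta-function, the continuation of $\sum_{n\ge0}(n+\a)^{-s}$, so that $\z(s,1)=\z(s)$. The letter $T$ stands for a large real number, and $\meas$ for Lebesgue measure.

Bohr and Courant~\cite{BC} proved that the curve $t\mapsto\z(\sigma+it)$ is dense in $\C$ when $1/2<\sigma<1$. The same holds for $\z(\sigma+it,\a)$ with $\a$ rational or transcendental, by the universality theorems of Bagchi~\cite{Ba} and Gonek~\cite{Go}. In 1979 Ramachandra asked whether the values of $\z(s)$ are still dense when $\sigma=1/2$ (see~\cite[\S11.13]{Ti} and~\cite{KN}). The classical arguments approximate the function in mean by a Dirichlet polynomial of bounded length, and on the critical line there is no such approximation.

Kowalski and Nikeghbali~\cite{KN} deduced an affirmative answer from a strong form of the Keating--Snaith moment conjectures; see also~\cite{DKN}. Assuming the Riemann hypothesis, Mishou proved denseness on the critical line for the Euler--Zagier double sum with equal arguments, by using the values of $\z(s)$ on the line $\Re(s)=1$. We refer to Endo~\cite{En} for this result and for multiple sums. In the other direction, Garunk\v{s}tis and Steuding~\cite{GS} showed that the points $(\z(\frac12+it),\z'(\frac12+it))$ are not dense in $\C^2$.

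For irrational $\a$, what is known about the distribution on the critical line comes from moments. Rane~\cite{Ra} proved for every $\a$ that
\[
\int_0^T|\z(\tfrac12+it,\a)|^2\,dt\sim T\log T,
\]
and Heap and Sahay~\cite{HS} proved that
\[
\int_T^{2T}|\z(\tfrac12+it,\a)|^4\,dt\ll T(\log T)^2
\]
when $\a$ is irrational with irrationality exponent less than $3$. They conjectured that for almost all $\a$ the values follow a complex Gaussian law of variance $\log T$. Even such a law does not imply denseness, since it concerns regions of diameter about $\sqrt{\log T}$ and allows the curve to miss any fixed disk.

In this article we study the values in fixed disks. We show that the curve $\z(\frac12+it,\a)$ is dense for all $\a$ outside a set of Hausdorff dimension zero, and that for almost all $\a$ it is equidistributed with respect to area. To our knowledge, denseness had not been established for any value of $\a$. Our exceptional set is not explicit and it contains $\a=1$, so Ramachandra's question for $\z(s)$ itself remains open.

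From now on $s=\frac12+it$. We write $e(x)=e^{2\pi ix}$, identify $\C$ with $\R^2$, and put $\xi\cdot z=\Re(\bar\xi z)$. For a function $f$ of $t$ we set
\[
\av f=\frac1T\int_T^{2T}f(t)\,dt,\qquad \|f\|=\av{|f|^2}^{1/2}.
\]
The distribution of $f$ always refers to a uniformly chosen $t\in[T,2T]$. The symbols $\bE$ and $\bP$ are used for other random variables.

\section{Main Results and an Outline of the Argument}

Our principal result is

\begin{theorem}\label{thm dense}
There is a set $\E\subset(0,1]$ of Hausdorff dimension zero such that, for every $\a\in(0,1]\setminus\E$, the set
\[
\{\z(\tfrac12+it,\a):t>0\}
\]
is dense in $\C$. More precisely, for each such $\a$ there are a number $A$ and a sequence of values $T\to\infty$ such that, for every open disk $\mathcal S\subset\C$ and all sufficiently large $T$ in the sequence,
\[
\meas\{t\in[T,2T]:\z(\tfrac12+it,\a)\in\mathcal S\}\gg_{\a,\mathcal S}\frac{T}{(\log T)^A}.
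\]
\end{theorem}

If we discard a set of measure zero, we can determine the frequency of these visits.

\begin{theorem}\label{thm local}
For almost every $\a\in(0,1]$ the following holds. If $\mathcal S\subset\C$ is bounded and Jordan measurable, then, as $T\to\infty$,
\[
\meas\{t\in[0,T]:\z(\tfrac12+it,\a)\in\mathcal S\}
=\Big(\frac{\meas(\mathcal S)}{\pi}+o(1)\Big)\frac{T}{\log T}.
\]
\end{theorem}

Both theorems rest on a formula for a joint characteristic function. To state it, put $T_m=\exp(m^{5/4})$. Given $T$, define $j$, $L$ and $\Delta$ by
\[
T_{j-1}<T\le T_j,\qquad L=j^{5/4},\qquad \Delta=j^{1/4}.
\]
Thus $L=j\Delta\sim\log T$, and
\begin{equation}\label{ratio}
\Delta\le\log(T_{m+1}/T_m)\le2\Delta\qquad(j/2\le m\le j+3).
\end{equation}
For $j/2\le h\le j$ let $N_h=\lfloor T_j/T_h\rfloor-1$, and define the tail
\[
R_h=R_h(t,\a)=\z(s,\a)-\sum_{0\le n<N_h}(n+\a)^{-s}.
\]
In particular $R_j=\z(s,\a)$.

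For an integer $C\ge2$, let $\D_C$ be the set of $\a\in[1/C,1]$ such that
\begin{equation}\label{dioph}
\Big|\prod_{n\in\mathcal A}(n+\a)-\prod_{n\in\mathcal B}(n+\a)\Big|\ge N^{-Cm^2}
\end{equation}
for all integers $N\ge2$, $m\ge1$ and all pairs of different multisets $\mathcal A,\mathcal B$ of integers in $[0,N)$ with $|\mathcal A|+|\mathcal B|\le m$. We shall see that the sets $\D_C$ cover $(0,1]$ apart from a set of dimension zero. Implied constants, and the meaning of ``large'', may depend on $C$.

\begin{theorem}\label{thm chf}
Fix $C\ge2$. There are constants $0<c<1$ and $C_1\ge80$, and sets $\E_h\subset\D_C$ for $h\ge1$, with the following properties.
\begin{itemize}
\item[i)] The part of $\E_h$ in any interval of length $1/T_{h+1}$ can be covered by $\exp(O(\log^22h))$ intervals of length $1/T_{h+2}$.
\item[ii)] Let $T$ be large, let $h,k,r$ be positive integers, and let $u,\xi\in\C$. Suppose that
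\begin{equation}\label{admissible}
j/2\le h,\quad h+C_1\le k\le j,\quad r^2(j-h)\le cj,\quad |u|,|\xi|\le L.
\end{equation}
Put $W=|\xi|^2\log(T_k/T_h)$ and
\[
\eps=\frac{e^{-cW}}{\sqrt{k-h}}+\Big(\frac{C_1W}{r}\Big)^{r/2}+e^{-\log^2L}.
\]
Then, for every $\a\in\D_C\setminus\E_h$,
\[
\av{e\big(u\cdot R_h+\xi\cdot(R_k-R_h)\big)}
=e^{-\pi^2W}\av{e(u\cdot R_h)}+O(\eps).
\]
\end{itemize}
\end{theorem}

In other words, the short Dirichlet polynomial $R_k-R_h$ is nearly Gaussian and nearly independent of the tail $R_h$. The first of these assertions comes from computing moments, as in Selberg's work on $\log\z(s)$ (see~\cite{Ts}) and Lester's on $\z'/\z(s)$~\cite{Le}. The tail is too long to be treated in that way, so for the second assertion we vary $\a$. A change of size between $1/T_{h+2}$ and $1/T_{h+1}$ hardly affects the tail, but it replaces the polynomial by an almost independent copy. Only a few almost orthogonal functions can correlate with one and the same tail, and this gives the sparse sets $\E_h$.

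Theorem~\ref{thm chf} is then used twice. First, it shows that the characteristic function of $\z(s,\a)$ decays rapidly in a very long range. Along suitable sequences of $T$, any limit law of $\z(s,\a)/\sqrt L$ therefore has a smooth density $g$. Moreover, if the curve missed a disk, then $g$ would vanish to infinite order at the origin. Second, by adding short polynomials to the tail one after another, we steer the sum towards the origin and show that $g$ vanishes there to at most finite order. This proves Theorem~\ref{thm dense} without identifying $g$. For Theorem~\ref{thm local} we need to know in addition that $g$ is Gaussian. We obtain this for almost all $\a$ by viewing $\z(s,\a)$ as a sum of blocks that are lacunary in $\a$.

\section{The Characteristic Function of $\z(\frac12+it,\a)$}

We make repeated use of the mean value theorem of Montgomery and Vaughan~\cite{MV}. If $\lambda_n$ are distinct real numbers and $d_n=\inf_{m\ne n}|\lambda_m-\lambda_n|$, it states that
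\begin{equation}\label{MV}
\Big\|\sum_na_ne^{i\lambda_nt}\Big\|^2=\sum_n|a_n|^2\Big(1+O\Big(\frac1{Td_n}\Big)\Big).
\end{equation}
We begin with the sets $\D_C$ and the tails.

\begin{lemma}\label{lem dioph}
The set $(0,1]\setminus\bigcup_C\D_C$ has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
For given $N$ and $m$ there are at most $(2N+1)^m\le N^{3m}$ pairs $\mathcal A,\mathcal B$. For each pair the difference in \eqref{dioph} is a nonzero polynomial in $\a$ with integer coefficients and degree at most $m$. If \eqref{dioph} fails, then $\a$ is within $N^{-Cm}$ of one of its roots. Hence, for any $\eta>0$, the set $(0,1]\setminus\D_C$ is covered by intervals $I$ with
\[
\sum_I|I|^\eta\le C^{-\eta}+\sum_{N\ge2}\sum_{m\ge1}mN^{3m}(2N^{-Cm})^\eta.
\]
The right-hand side tends to zero as $C\to\infty$.
\end{proof}

\begin{lemma}\label{lem tail}
Let $j/2\le h\le j$ and $\a,\a'\in[1/C,1]$. Then $\|R_h\|\ll\sqrt L$. If $h<j$ and $|\a-\a'|\le1/T_{h+1}$, then
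\[
\|R_h(t,\a)-R_h(t,\a')\|\ll e^{-\Delta}.
\]
\end{lemma}

\begin{proof}
For $T\le t\le2T$ we have $\z(s,\a)=\sum_{0\le n\le T}(n+\a)^{-s}+O(T^{-1/2})$ (see~\cite[Chapter III]{KV}). Since $N_h\le T$, the first bound follows from \eqref{MV}. Next, $R_h=\z(s,\a+N_h)$, so that
\[
\frac{\partial R_h}{\partial\a}=-s\sum_{n\ge N_h}(n+\a)^{-s-1}.
\]
By \eqref{MV} the norm of this function is $\ll T/N_h\ll T_h$. Integrating from $\a$ to $\a'$ and using \eqref{ratio} gives the second bound.
\end{proof}

\subsection{Short Dirichlet Polynomials}

The next lemma follows the pattern of~\cite[\S3.1]{Le}, with \eqref{dioph} in place of unique factorization.

\begin{lemma}\label{lem poly}
Let $\a\in\D_C$, and let $N\ge2$ and $r\ge1$ be integers with $r^2\log N\le(\log T)/(28C)$. Let $b_n$, $0\le n<N$, be complex numbers with $|b_n|\le N$, and put
\[
X(t)=\Re\sum_nb_n(n+\a)^{-it},\quad V=\sum_n|b_n|^2,\quad V'=\sum_n\min(1,|b_n|^2).
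\]
There is an absolute constant $c_0>0$ such that, for all real $t_0$ and $H\ge\sqrt T$,
\begin{equation}\label{poly}
\begin{split}
\frac1H\int_{t_0}^{t_0+H}e^{iX(t)}\,dt
=e^{-V/4}&+O\Big(e^{-c_0V'}\sum_n\min(1,|b_n|^4)\Big)\\
&+O\big((V/r)^r+T^{-1/4}\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_n$ be independent and uniform on the unit circle, and set $\widetilde X=\Re\sum b_n\omega_n$. For $m\le2r$, expanding $X(t)^m$ gives a linear combination of the functions
\[
\prod_{n\in\mathcal A}(n+\a)^{-it}\prod_{n\in\mathcal B}(n+\a)^{it},\qquad |\mathcal A|+|\mathcal B|=m,
\]
and the absolute values of the coefficients add up to at most $N^{4r}$. The terms with $\mathcal A=\mathcal B$ contribute $\bE\widetilde X^m$. In every other term the frequency has absolute value at least $N^{-4Cr^2-2r}$, by \eqref{dioph}. The mean of $X^m$ over $[t_0,t_0+H]$ therefore differs from $\bE\widetilde X^m$ by at most $2N^{7Cr^2}/H\le2T^{-1/4}$.

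We have $\bE\widetilde X^{2r}\le r!\,V^r$ and $r!/(2r)!\le r^{-r}$. So Taylor's formula with $2r$ terms shows that the left-hand side of \eqref{poly} equals
\[
\bE e^{i\widetilde X}+O\big((V/r)^r+T^{-1/4}\big).
\]
Here $\bE e^{i\widetilde X}=\prod_nJ_0(|b_n|)$, where $J_0$ is the Bessel function. For real $x$, both $|J_0(x)|$ and $e^{-x^2/4}$ are at most $\exp(-c_0\min(1,x^2))$, while $J_0(x)-e^{-x^2/4}\ll\min(1,x^4)$. Replacing the factors one at a time completes the proof.
\end{proof}

We now compare two nearby parameters. In the notation of Theorem~\ref{thm chf}, write
\[
B_\a=R_k-R_h=\sum_{N_k\le n<N_h}(n+\a)^{-s},\qquad Y_\a=e(\xi\cdot B_\a)-e^{-\pi^2W}.
\]

\begin{lemma}\label{lem orth}
Let $c$ be sufficiently small and $C_1$ sufficiently large, and assume \eqref{admissible}. If $\a,\a'\in\D_C$ and $1/T_{h+2}\le|\a-\a'|\le1/T_{h+1}$, then
\[
\av{Y_\a\overline{Y_{\a'}}}\ll\eps^2.
\]
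\end{lemma}

\begin{proof}
Take $c\le1/(60C)$. By \eqref{ratio} and \eqref{admissible},
\[
r^2\log(T_j/T_h)\le2cL\le(\log T)/(28C).
\]
Thus Lemma~\ref{lem poly} is available with $N=N_h$. Also $N_h\le T^{1/56}$ and $T_h\ge T^{55/56}$. Observe that
\[
\sum_{N_k\le n<N_h}\frac1{n+\a}=\log(T_k/T_h)+O(1),\qquad |\xi|^2\Delta\le\frac{W}{k-h}.
\]

Suppose that $b_n$ is supported on $[N_k,N_h)$ and that, with $a=1$ or $2$,
\begin{equation}\label{coeffs}
|b_n|\le\frac{4\pi|\xi|}{\sqrt{n+\a}},\qquad V=4\pi^2aW+O(|\xi|^2\Delta).
\end{equation}
We claim that the right-hand side of \eqref{poly} is then $e^{-a\pi^2W}+O(\eps^2)$. Indeed, since $|\xi|\le L$, we have $|b_n|\le N_h$ and
\[
\sum_n\min(1,|b_n|^4)\ll|\xi|^2,\qquad V-V'\ll|\xi|^2\log L\ll|\xi|^2\Delta.
\]
For large $C_1$ it follows that $W\le V'\le V\le80W$. Hence the error is
\[
\ll\frac{W}{k-h}\big(e^{-W/4}+e^{-c_0W}\big)+\Big(\frac{80W}{r}\Big)^r+T^{-1/4}\ll\eps^2,
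\]
provided $c$ is small. Taking $b_n=2\pi\bar\xi(n+\a)^{-1/2}$, we obtain
\begin{equation}\label{one}
\av{e(\xi\cdot B_\a)}=e^{-\pi^2W}+O(\eps^2),
\end{equation}
and the same holds for $\a'$.

Next put $\delta_n=\log((n+\a')/(n+\a))$, so that $\delta_n\ll1/T_h$. For $t_0\le t\le t_0+\sqrt T$ we have $e^{-s\delta_n}=e^{-it_0\delta_n}+O(\sqrt T/T_h)$. Consequently,
\[
2\pi\xi\cdot(B_\a-B_{\a'})=\Re\sum_{N_k\le n<N_h}b_n(n+\a)^{-it}+O(T^{-1/4}),
\]
where now $b_n=2\pi\bar\xi(n+\a)^{-1/2}(1-e^{-it_0\delta_n})$. These coefficients satisfy \eqref{coeffs} with $a=2$ whenever
\begin{equation}\label{cov}
\sum_{N_k\le n<N_h}\frac{e^{it_0\delta_n}}{n+\a}\ll\Delta.
\end{equation}
By \eqref{ratio}, the terms with $n<e^\Delta$ or $n>T/T_{h+3}$ contribute $O(\Delta)$. The sequence $\delta_n$ is monotone, and $|\delta_n-\delta_{n+1}|\ge|\a-\a'|/(n+2)^2$. So by \eqref{MV} the sum of the remaining terms has mean square
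\[
\ll\sum_{e^\Delta\le n\le T/T_{h+3}}\Big(\frac1{n^2}+\frac{T_{h+2}}T\Big)\ll e^{-\Delta}
\]
over $t_0\in[T,2T]$. Thus \eqref{cov} holds outside a proportion $O(e^{-\Delta})=O(\eps^2)$ of these $t_0$. Applying Lemma~\ref{lem poly} with $H=\sqrt T$ and averaging over $t_0$, we find that
\[
\av{e(\xi\cdot(B_\a-B_{\a'}))}=e^{-2\pi^2W}+O(\eps^2).
\]
The lemma follows from this and \eqref{one} on multiplying out $Y_\a\overline{Y_{\a'}}$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm chf}}

Let $C_2\ge1$ be an admissible implied constant in Lemma~\ref{lem orth}. Fix $h$ and a tuple $(T,k,r,u,\xi)$ satisfying \eqref{admissible}, with $T$ large. Call $\a\in\D_C$ \emph{exceptional} for this tuple if
\begin{equation}\label{exc}
\big|\av{e(u\cdot R_h(t,\a))\,Y_\a}\big|>3C_2\eps.
\end{equation}
Suppose that $\a_1,\dots,\a_K$ are exceptional, lie in an interval of length $1/T_{h+1}$, and are at least $1/T_{h+2}$ apart. Put $F=e(u\cdot R_h(t,\a_1))$. By Lemma~\ref{lem tail},
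\[
|\av{FY_{\a_m}}|\ge3C_2\eps-O(Le^{-\Delta})\ge2C_2\eps\qquad(1\le m\le K).
\]
Choose $\vartheta_m$ of modulus one with $\vartheta_m\av{FY_{\a_m}}>0$. Cauchy's inequality and Lemma~\ref{lem orth} give
\[
(2C_2\eps K)^2\le\Big\|\sum_m\vartheta_mY_{\a_m}\Big\|^2\le4K+C_2\eps^2K^2.
\]
Hence $K\le2\eps^{-2}\le2e^{2\log^2L}$. By taking a maximal such collection, we cover the exceptional points of the interval by at most $4e^{2\log^2L}$ intervals of length $1/T_{h+2}$.

For each $j$ with $h<j\le2h$, put $\eta=e^{-2\log^2L}$ and consider only the tuples with $\log T\in L+\eta\mathbb Z$ and $u,\xi\in\eta\mathbb Z[i]$. There are $\exp(O(\log^22h))$ of these in all. Let $\E_h$ consist of the points that are exceptional for at least one of them. Then i) holds.

Given an arbitrary tuple, round $\log T$ up, and round the coordinates of $u$ and $\xi$ towards zero, to reach one of these special tuples. This preserves $j$ and \eqref{admissible}, and it increases $\eps$ by at most a bounded factor. By Lemma~\ref{lem tail}, it changes the mean value in \eqref{exc} by $O(\eta L^2)=O(\eps)$. That mean value is therefore $O(\eps)$ for all $\a\in\D_C\setminus\E_h$, which is ii). \qed

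\subsection{Decay of the Characteristic Function}

Say that $h$ is \emph{good} for $\a\in\D_C$ if $\a\notin\E_h$. For $0<\kappa\le1/4$, say that $j$ is \emph{$\kappa$-regular} for $\a$ if, for every real $q$ with $2\le q\le j/2$, at least $\kappa q$ good indices $h$ satisfy
\[
\kappa q\le j-h\le q.
\]

\begin{lemma}\label{lem regular}
For every $\a\in\D_C$ outside a set of Hausdorff dimension zero, there is a $\kappa$ such that infinitely many $j$ are $\kappa$-regular. For almost every $\a\in\D_C$, all large $j$ are $\frac14$-regular.
\end{lemma}

\begin{proof}
Let $G(n)$ be the number of good $h<n$. Fix $\eta>0$ and let $n$ be large. Consider those $\a$ whose good indices below $n$ form a given set of size at most $\eta n$. Cover $[0,1]$ by intervals of length $1/T_2$, and for $h=1,\dots,n-1$ pass from length $1/T_{h+1}$ to length $1/T_{h+2}$. If $h$ is good, this multiplies the number of intervals by at most $\exp(2n^{1/4})$. Otherwise a factor $\exp(O(\log^2n))$ suffices, by Theorem~\ref{thm chf}. There are at most $2^n$ choices for the set of good indices. Hence $\{\a\in\D_C:G(n)\le\eta n\}$ is covered by
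\[
\exp\big(2\eta n^{5/4}+O(n\log^2n)\big)\le T_{n+1}^{3\eta}
\]
intervals of length $1/T_{n+1}$. Since $\sum_nT_{n+1}^{-\eta}$ converges, the points that lie in infinitely many of these sets form a set of dimension at most $4\eta$. It follows that $\liminf G(n)/n>0$ outside a set of dimension zero.

For such an $\a$ we argue as in the lemma of Pliss~\cite{Pl}. Choose $\kappa$ so that $G(n)-4\kappa n\to\infty$. There are then infinitely many $j$ with $G(j)-4\kappa j\ge G(n)-4\kappa n$ for all $n\le j$. Taking $n=j-\lfloor q\rfloor$, we find at least $2\kappa q$ good $h$ with $1\le j-h\le q$. Fewer than $\kappa q$ of them have $j-h<\kappa q$, so $j$ is $\kappa$-regular.

Finally, $\E_h$ has outer measure at most $\exp(-h^{1/4}+O(\log^22h))$. By the Borel--Cantelli lemma, for almost every $\a\in\D_C$ all large $h$ are good. This gives the second assertion.
\end{proof}

Write $\Phi(\xi)=\av{e(\xi\cdot\z(s,\a))}$.

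\begin{lemma}\label{lem decay}
Let $j$ be $\kappa$-regular for $\a\in\D_C$. For $|\xi|\le L^{1/20}$ and every $A>0$,
\[
\Phi(\xi)\ll_{A,\kappa}\big(1+|\xi|\sqrt L\big)^{-A}.
\]
\end{lemma}

\begin{proof}
Constants here may depend on $\kappa$. Put $K=|\xi|\sqrt L\le L^{11/20}$; we may assume that $K$ is large. Let $q=\max(jK^{-3/2},C_1/\kappa)$, and choose a good $h$ with $\kappa q\le j-h\le q$. We apply Theorem~\ref{thm chf} with $k=j$, $u=\xi$ and $r=\lceil e^2C_1W\rceil$. By \eqref{ratio}, $W\asymp K^2q/j\ge K^{1/2}$. Since $j=L^{4/5}$,
\[
\frac{r^2(j-h)}j\ll K^4\Big(\frac qj\Big)^3\ll K^{-1/2}+L^{-1/5},
\]
so \eqref{admissible} holds. We conclude that $\Phi(\xi)\ll e^{-cW}+e^{-\log^2L}\ll_AK^{-A}$.
\end{proof}

\section{The Values in a Fixed Disk}

\subsection{Limit Laws Near the Origin}

In this subsection we fix $\a\in\D_C$ and $\kappa$. We let $T\to\infty$ along a sequence for which $j$ is $\kappa$-regular and $\z(s,\a)/\sqrt L$ converges in distribution to a random variable $Z$.

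\begin{lemma}\label{lem invert}
The variable $Z$ has a density $g\in C^\infty(\R^2)$. For every $\phi\in C_c^\infty(\R^2)$ and every multi-index $\beta$,
\[
L^{1+|\beta|/2}\av{(\partial^\beta\phi)(\z(s,\a))}\longrightarrow(-1)^{|\beta|}\,\partial^\beta g(0)\int_{\R^2}\phi.
\]
\end{lemma}

\begin{proof}
Let $\psi(w)=\bE e(w\cdot Z)=\lim\Phi(w/\sqrt L)$. By Lemma~\ref{lem decay}, $\psi$ decays faster than any power of $|w|$. So $Z$ has the smooth density $g(z)=\int\psi(w)e(-w\cdot z)\,dw$. With $\widehat\phi(\xi)=\int\phi(z)e(-\xi\cdot z)\,dz$, Fourier inversion gives
\[
\av{(\partial^\beta\phi)(\z(s,\a))}=\int_{\R^2}(2\pi i\xi)^\beta\,\widehat\phi(\xi)\Phi(\xi)\,d\xi.
\]
The range $|\xi|>L^{1/20}$ contributes $O_{A,\phi,\beta}(L^{-A})$ for every $A$, by the decay of $\widehat\phi$. In the remaining range we substitute $\xi=w/\sqrt L$ and use dominated convergence, which Lemma~\ref{lem decay} justifies. After multiplication by $L^{1+|\beta|/2}$ the limit is $\widehat\phi(0)\int(2\pi iw)^\beta\psi(w)\,dw$, as required.
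\end{proof}

We want one of these limits to be nonzero. The following lemma supplies a single step towards the origin.

\begin{lemma}\label{lem step}
Let $X,Y$ be complex random variables and let $\theta>0$. Suppose that, for all $u,\xi\in\C$,
\begin{equation}\label{step}
\bE e(u\cdot X+\xi\cdot Y)=e^{-\pi^2\theta^2|\xi|^2}\,\bE e(u\cdot X)+O(|\xi|^5).
\end{equation}
Then, for every $\rho\ge0$,
\[
\bP\big(|X+Y|\le\max(\rho-\theta/20,\,164\theta)\big)\ge\frac1{100}\,\bP(|X|\le\rho).
\]
\end{lemma}

\begin{proof}
By scaling we may take $\theta=1$. The identity $2(1-\cos x)^2=3-4\cos x+\cos2x$ and the case $u=0$ show that $\bE(1-\cos(2\pi\xi\cdot Y))^2\ll|\xi|^4$. Hence $\bE|Y|^4<\infty$, by Fatou's lemma. We may therefore compare the Taylor coefficients of order at most four at $\xi=0$ in \eqref{step}. As $u$ is arbitrary, the uniqueness theorem for Fourier transforms shows that the conditional moments of $Y$ given $X$, up to order four, are those of a standard complex Gaussian.

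Condition on $X=x$, write $x=-|x|\omega$ with $|\omega|=1$, and set $U=\omega\cdot Y$. Conditionally,
\[
\bE U=0,\qquad\bE U^2=\tfrac12,\qquad\bE U^4=\tfrac34,\qquad\bE|Y|^4=2.
\]
H\"older's inequality gives $\bE|U|\ge(\bE U^2)^{3/2}(\bE U^4)^{-1/2}>2/5$. Thus
\[
\tfrac15\le\bE\max(U,0)\le\tfrac1{10}+\big(\tfrac12\bP(U>\tfrac1{10})\big)^{1/2},
\]
and $\bP(U>\frac1{10})\ge\frac1{50}$. Also $\bP(|Y|>4)\le\frac1{128}$. So with conditional probability at least $\frac1{100}$ we have both $U>\frac1{10}$ and $|Y|\le4$. On this event, if $|x|\ge160$, then
\[
|x+Y|^2\le|x|^2-\tfrac15|x|+16\le\big(|x|-\tfrac1{20}\big)^2,
\]
and if $|x|<160$, then $|x+Y|\le164$. It remains to integrate over $|x|\le\rho$.
\end{proof}

\begin{lemma}\label{lem nonflat}
There is a multi-index $\beta$ with $\partial^\beta g(0)\ne0$.
\end{lemma}

\begin{proof}
For $m\ge0$ put $x_m=(c/25)(\kappa/2)^m$. By Lemma~\ref{lem tail} we can choose a constant $\rho_0$ such that $\|R_h\|^2\le\rho_0^2L/2$ for $j/2\le h\le j$. Set $\rho_{m+1}=240\sqrt{x_m}$, and let $n_m$ be the least positive integer with
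\begin{equation}\label{nm}
\tfrac1{20}\sqrt{\kappa x_mn_m/2}\ge\rho_m.
\end{equation}
Since $\rho_m^2/x_m$ is constant for $m\ge1$, we have $n_m=n_1$ for all $m\ge1$.

Fix $M\ge1$ and let $j$ be large. For $0\le m<M$, call the range
\[
\kappa x_mj\le j-h\le x_mj
\]
the $m$th window. It contains at least $\kappa x_mj$ good indices, and its distance from the later windows and from $j$ is at least $\kappa x_mj/2$. From the $m$th window choose $n_m$ good indices that are at least $\kappa x_mj/(2n_m)$ apart. List all the chosen indices in increasing order and append $j$, obtaining $h_0<h_1<\dots<h_n=j$, where $n=n_0+(M-1)n_1$.

By Lemma~\ref{lem tail} we may pass to a subsequence along which $(R_{h_a}/\sqrt L)_{0\le a\le n}$ converges jointly in distribution to some $(X_a)_{0\le a\le n}$, and along which
\[
L^{-1}\log(T_{h_{a+1}}/T_{h_a})\longrightarrow\theta_a^2\qquad(0\le a<n).
\]
Then $X_n$ has the law of $Z$, and $\bP(|X_0|\le\rho_0)\ge1/2$. If $h_a$ lies in the $m$th window, then \eqref{ratio} gives
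\begin{equation}\label{theta}
\kappa x_m/(2n_m)\le\theta_a^2\le2x_m.
\end{equation}
Apply Theorem~\ref{thm chf} with $h=h_a$, $k=h_{a+1}$, $r=5$, and with $u/\sqrt L$, $\xi/\sqrt L$ in place of $u$, $\xi$. Since $k-h\to\infty$, in the limit we obtain \eqref{step} with $X=X_a$, $Y=X_{a+1}-X_a$ and $\theta=\theta_a$.

Now use Lemma~\ref{lem step} for $a=0,\dots,n-1$ in turn. By \eqref{nm} and \eqref{theta}, the $n_m$ steps that start in the $m$th window satisfy $\sum\theta_a/20\ge\rho_m$, and each has $164\theta_a\le\rho_{m+1}$. They therefore take the radius $\rho_m$ to a radius at most $\rho_{m+1}$, at the cost of a factor $100^{-n_m}$ in probability. Hence
\[
\bP(|Z|\le\rho_M)\ge\tfrac12\,100^{-n_0-(M-1)n_1}\qquad(M\ge1).
\]
As $\rho_M$ decreases geometrically, the right-hand side is bounded below by a constant times a fixed power of $\rho_M$. If every derivative of $g$ vanished at the origin, the left-hand side would be $O_A(\rho_M^A)$ for every $A$, a contradiction.
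\end{proof}

\subsection{The Proof of Theorem \ref{thm dense}}

Let $\E$ be the union of the set in Lemma~\ref{lem dioph} and, over all $C$, of the sets of dimension zero in Lemma~\ref{lem regular}. This countable union has dimension zero. If $\a\notin\E$, there are $C$ and $\kappa$ such that $\a\in\D_C$ and infinitely many $j$ are $\kappa$-regular. Let $T=T_j$ for these $j$. By Lemma~\ref{lem tail} we may pass to a subsequence along which $\z(s,\a)/\sqrt L$ converges in distribution. Take $\beta$ from Lemma~\ref{lem nonflat}.

Given an open disk $\mathcal S$, choose $\phi\in C_c^\infty(\mathcal S)$ with $\int\phi=1$. Since $\partial^\beta\phi$ is bounded and supported in $\mathcal S$, Lemma~\ref{lem invert} shows that
\[
\frac1T\meas\{t\in[T,2T]:\z(s,\a)\in\mathcal S\}
\gg\big|\av{(\partial^\beta\phi)(\z(s,\a))}\big|\gg L^{-1-|\beta|/2}
\]
for all large $T$ in the subsequence, with constants depending on $\a$ and $\mathcal S$. This proves the theorem with $A=1+|\beta|/2$. \qed

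\subsection{The Proof of Theorem \ref{thm local}}

The additional input we need is the Gaussian law on the scale $\sqrt{\log T}$ predicted in~\cite{HS}. Its proof adapts the method of Salem and Zygmund~\cite{SZ} and McLeish~\cite{Mc}.

\begin{lemma}\label{lem clt}
For almost every $\a\in[1/C,1]$ and all $w\in\C$, we have $\Phi(w/\sqrt{\log T})\to e^{-\pi^2|w|^2}$ as $T\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem tail} it suffices to treat a fixed $w\in\mathbb Q[i]$ and the values $T=\exp(\sqrt\nu)$, $\nu\in\mathbb N$, whose consecutive ratios tend to one. Constants may depend on $w$. Put $\ell=\log T$, $\lambda=\ell^{1/2}$ and $\gamma=\ell^{1/4}$. Call a quantity \emph{negligible} if the integral of its absolute value over $\a\in[1/C,1]$ is $O(e^{-\gamma/10})$. A negligible quantity tends to zero for almost every $\a$, because these integrals are summable over $\nu$.

\smallskip
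\emph{Step 1: division into blocks.}
Let $\tau=\sqrt{t/2\pi}$ and $\omega(x)=\frac1{2\pi i}\int_{(1)}x^{-z}e^{z^2}\,dz/z$. The approximate functional equation in~\cite[\S3]{HS} states that
\[
\z(s,\a)=\sum_{n\ge0}\frac{\omega((n+\a)/\tau)}{(n+\a)^s}
+\chi(s)\sum_{n\ge1}\frac{\omega(n/\tau)e(-n\a)}{n^{1-s}}+O_\a(t^{-1/2}),
\]
where $\chi(s)$ is the factor in $\z(s)=\chi(s)\z(1-s)$, so that $|\chi(s)|=1$. For $n\le\sqrt T$ move the line of integration to $\Re z=-1$, collecting the residue $1$. By \eqref{MV} and Minkowski's inequality, the new integrals and the terms with $n>\sqrt T$ contribute $O(1)$ in norm.

Let $J=\lfloor\lambda/2\rfloor-2$. For $1\le a\le J$ put $\mathcal N_a=\{n:a\lambda<\log n\le(a+1)\lambda-\gamma\}$ and
\[
P_a=\chi(s)\sum_{n\in\mathcal N_a}\frac{e(-n\a)}{n^{1-s}},\qquad
P_{2J+1-a}=\sum_{n\in\mathcal N_a}\frac1{(n+\a)^s}.
\]
All these $n$ lie in $(e^\lambda,M]$, where $M=\sqrt Te^{-\lambda}$. The reciprocals of the omitted positive integers up to $\sqrt T$ add up to $O(\lambda+J\gamma)$. Hence
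\begin{equation}\label{blocks}
\Big\|\z(s,\a)-\sum_{a\le2J}P_a\Big\|^2\ll_\a\ell^{3/4}.
\end{equation}

\smallskip
\emph{Step 2: fourth moments.}
Let $a,b$ both lie in $[1,J]$ or both lie in $(J,2J]$. Expand $\av{|P_aP_b|^2}$ and $\av{P_a^2\overline{P_b}^{\,2}}$ as sums over $n_1,\dots,n_4$, where $n_3,n_4$ come from the conjugated factors. The factors $\chi(s)$ cancel. We claim that the terms with $\{n_1,n_2\}\ne\{n_3,n_4\}$ make a negligible contribution, even after summation over $a$ and $b$.

Write $p=n_1n_2$, $p'=n_3n_4$ and $y=n_1+n_2-n_3-n_4$. Then $(p-p',y)\ne(0,0)$, and by symmetry we may assume $p\ge p'$. For $a,b>J$ the corresponding term is
\[
\ll\frac1{\sqrt{pp'}}\min\Big(1,\frac p{T|p-p'+y\a|}\Big).
\]
On separating the cases $p-p'\ge2|y|$ and $p-p'<2|y|$, we see that its integral over $\a$ is $\ll\ell\sqrt{p/p'}/(T(1+p-p'))$. The same bound holds when $a,b\le J$ and $p>p'$. With $d$ the divisor function, the total is
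\[
\ll\frac\ell T\sum_{p'\le p\le M^2}\frac{d(p)d(p')\sqrt{p/p'}}{1+p-p'}
\ll\frac{\ell^5M^2}T=\ell^5e^{-2\lambda}.
\]
There remains the case $a,b\le J$ and $p=p'$. Here we may write
\[
(n_1,n_2,n_3,n_4)=(m_1m_2,\,m_3m_4,\,m_1m_3,\,m_2m_4),
\]
so that $y=(m_1-m_4)(m_2-m_3)\ne0$. The term equals $e(-y\a)/p$, and $1/p\le e^{-\lambda/4}p^{-7/8}$. Since $\sum_{m\ge1}(m(m+q))^{-7/8}\ll q^{-3/4}$ for $q\ge1$, the total coefficient of $e(-y\a)$ is $\ll e^{-\lambda/4}d(|y|)|y|^{-3/4}$. Parseval's identity now proves the claim.

Let $v_a=\lambda+O(\gamma)$ be the sum of the squared moduli of the coefficients of $P_a$. By \eqref{MV}, $\|P_a\|^2=v_a(1+O(T^{-1/2}))$. The diagonal terms of the two fourth moments are $v_av_b+O(\lambda^2\mathbf 1_{a=b})$ and $O(\lambda^2\mathbf 1_{a=b})$, respectively. So for almost every $\a$ and all large $\nu$,
\[
\Big\|\sum_{a\le2J}(|P_a|^2-v_a)\Big\|^2+\Big\|\sum_{a\le2J}P_a^2\Big\|^2+\sum_{a\le2J}\av{|P_a|^4}\ll\ell^{3/2}.
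\]
Put
\[
X_a=\frac{2\pi\,w\cdot P_a}{\sqrt\ell},\quad S_a=\sum_{b\le a}X_b,\quad U_a=\sum_{b\le a}X_b^2,\quad V=2\pi^2|w|^2.
\]
Since $2(w\cdot P)^2=|wP|^2+\Re(\bar w^2P^2)$ and $\sum v_a\sim\ell$, we deduce that, for almost every $\a$,
\begin{equation}\label{qv}
\|U_{2J}-V\|\to0,\qquad\sum_{a\le2J}\av{|X_a|^3}\to0.
\end{equation}

\smallskip
\emph{Step 3: lacunarity.}
Choose $\varrho\in C_c^\infty(\R)$ with $\varrho(y)=e^{(y-V)/2}$ for $0\le y\le V+1$, and let $f_a=e^{iS_a}\varrho(U_a)$. By Taylor's formula,
\[
f_a-f_{a-1}=iX_af_{a-1}+X_a^2e^{iS_{a-1}}(\varrho'-\tfrac12\varrho)(U_{a-1})+O(|X_a|^3).
\]
The middle term vanishes unless $U_{a-1}>V+1$, so its sum over $a$ is $O(|U_{2J}-V|)$. Also $f_0=e^{-V/2}$ and $f_{2J}=e^{iS_{2J}}+O(|U_{2J}-V|)$. In view of \eqref{blocks} and \eqref{qv}, it only remains to prove that $\sum_a|\av{X_af_{a-1}}|$ is negligible.

For $1\le a\le J$ set $\Omega_a=e^{a\lambda}$ and $\Omega_{2J+1-a}=Te^{\gamma-(a+1)\lambda}$. Differentiation in $\a$ multiplies the $n$th term of $P_b$ by $-2\pi in$ if $b\le J$, and by $-s/(n+\a)$ if $b>J$. For $b<a\le2J$ these factors are $O(e^{-\gamma}\Omega_a)$. By \eqref{MV} we have $\|X_b\|\ll1$ and $\|\partial_\a X_b\|\ll e^{-\gamma}\Omega_a$, whence
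\[
\av{|\partial_\a f_{a-1}|}\ll\ell e^{-\gamma}\Omega_a.
\]
Divide $[1/C,1]$ into intervals $I$ of equal length $\delta\asymp e^{\gamma/2}/\Omega_a$, and on each $I$ replace $f_{a-1}$ by its value at the midpoint. Since $f_{a-1}$ is bounded, the change has norm $\ll\sqrt\ell\,e^{-\gamma/4}$. After this replacement,
\[
\int_I|\av{X_af_{a-1}}|\,d\a\ll\sup_{|\vartheta|\le1}\Big\|\int_I\vartheta(\a)P_a\,d\a\Big\|,
\]
the supremum being over measurable functions $\vartheta$.

If $a\le J$, the square of the last norm is $\ll\delta/\Omega_a$, by \eqref{MV} and Bessel's inequality. If $a>J$, the inner integral has the form $\int_0^\infty\Theta(x)x^{-s}\,dx$, where $|\Theta|\le1$ and $\Theta$ is supported on a set of measure at most $\delta T/\Omega_a$. Plancherel's identity
\[
\int_{\R}\Big|\int_0^\infty\Theta(x)x^{-s}\,dx\Big|^2dt=2\pi\int_0^\infty|\Theta(x)|^2\,dx
\]
gives the same bound. In both cases the norm is $\ll\delta e^{-\gamma/4}$. Summing over $I$ and $a$, and including the cost of the replacement, we obtain
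\[
\int_{1/C}^1\sum_{a\le2J}|\av{X_af_{a-1}}|\,d\a\ll\ell e^{-\gamma/4}.
\]
This is negligible, and the lemma follows.
\end{proof}

We can now complete the proof of Theorem~\ref{thm local}. By Lemmas~\ref{lem dioph}, \ref{lem regular} and~\ref{lem clt}, for almost every $\a$ the hypotheses of Lemma~\ref{lem invert} hold along every sequence $T\to\infty$, with $g(z)=e^{-|z|^2}/\pi$. The case $\beta=0$ gives
\[
(\log T)\av{\phi(\z(s,\a))}\longrightarrow\frac1\pi\int_{\R^2}\phi
\qquad\big(\phi\in C_c^\infty(\R^2)\big).
\]
The indicator function of $\mathcal S$ lies between two such functions whose integrals are arbitrarily close. Therefore
\[
\meas\{t\in[T,2T]:\z(s,\a)\in\mathcal S\}=\Big(\frac{\meas(\mathcal S)}\pi+o(1)\Big)\frac T{\log T}.
\]
Apply this with $T/2,T/4,\dots$ in place of $T$, stopping at about $\sqrt T$, and add the results. The theorem follows. \qed

\end{document}
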